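# The pressure in Brenier's variational model: global optimality conditions, Sobolev regularity, and failure of semiconcavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ambrosio and Figalli characterized action-minimizing generalized incompressible flows by two conditions involving the pressure. They proved necessity locally in time, because the pressure was not known to be integrable up to the initial and final times. We prove this integrability and obtain the conditions on the whole time interval, for all data. We also improve the regularity of the pressure from $BV$ to $W^{1,b}$ for every $b<d/(d-1)$, and prove that almost every trajectory satisfies Newton's equation. Finally, we construct a minimizer with discontinuous pressure. This disproves Brenier's semiconcavity conjecture for general data and shows that our range of Sobolev exponents is sharp for $d=2$, up to the endpoint.

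## 1. Introduction

### Setting

We use the model of [AF09], with the numbering of its arXiv version. Let $d\ge2$ and $Q=(0,1)\times\mathbb T^d$. The data are two probability measures $\gamma_i=\gamma_{i,a}\otimes da$ ($i=0,1$) on $\mathbb T^d\times\mathbb T^d$ with Lebesgue marginals. For example, measure-preserving maps $f,h$ give $\gamma_{0,a}=\delta_{f(a)}$ and $\gamma_{1,a}=\delta_{h(a)}$.

A *flow* is a probability law $\nu$ of a pair $(\omega,a)\in C([0,1];\mathbb T^d)\times\mathbb T^d$ such that $(\omega(i),a)$ has law $\gamma_i$ and
$$\mathcal A(\nu):=\mathbb E_\nu\int_0^1\tfrac12|\dot\omega|^2\,dt<\infty .$$
It is *incompressible* if $\omega(t)$ is uniformly distributed for every $t$. It is *optimal* if it minimizes $\mathcal A$ among incompressible flows.

Optimal flows $\eta=\eta_a\otimes da$ exist. Writing the minimal action as $E/2$, one has [AF09, Remark 3.1, Theorem 3.3]
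$$\mathbb E_\eta|\dot\omega(t)|^2=E\le 2d\quad\text{for a.e. }t .$$
The *pressure* $p$, normalized to have zero spatial mean, is determined by
$$\mathbb E_\eta\int_0^1\dot\omega\cdot\frac{d}{dt}\varphi(t,\omega(t))\,dt+\int_Qp\,\operatorname{div}\varphi=0\qquad\forall\varphi\in C_c^\infty(Q;\mathbb R^d).\tag{1.1}$$
It does not depend on the optimal flow $\eta$ [Br93; AF09, §6].

Throughout, $Y$ is a standard Gaussian vector in $\mathbb R^d$, independent of everything else. Following [AF09], put
$$f_\sigma(x)=\mathbb Ef(x+\sigma Y),\qquad Mf=\sup_{\sigma>0}|f|_\sigma,\qquad \bar p=\liminf_{\sigma\downarrow0}p_\sigma ,$$
all acting in the space variable. Then $\bar p=p$ a.e., $|\bar p|\le Mp$, and $M$ is bounded on $L^q(\mathbb T^d)$ for $q>1$. Define
$$N(\omega)=\int_0^1\big(|\dot\omega|^2+Mp(t,\omega)\big)dt,\qquad L(\omega)=\int_0^1\big(\tfrac12|\dot\omega|^2-\bar p(t,\omega)\big)dt,$$
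with $L=+\infty$ when $N=+\infty$, and
$$c(x,y)=\inf\{L(\omega):\omega(0)=x,\ \omega(1)=y\}.$$
Let $W_c$ be the optimal transport cost associated with $c$.

### Known results

*Optimality conditions.* Ambrosio and Figalli proved that, on each $[s,t]\subset(0,1)$, an optimal flow uses action-minimizing paths and optimal plans [AF09, Theorems 6.8, 6.11]. They also proved sufficiency [AF09, Theorem 6.12]. Their conclusions on $[0,1]$ assume $Mp\in L^1(Q)$, and they note that no global-in-time regularity of $p$ is known.

*Regularity.* Brenier [Br99] proved that $\nabla p$ is a locally finite measure. Ambrosio and Figalli [AF08] improved this to $p\in L^2_{\rm loc}((0,1);BV)$. To my knowledge this is still the best result; see the accounts in [CL25, §4.5] and [CP26, §1.2]. It does not give a meaning to $\nabla p$ along trajectories. Motivated by this problem, Figalli and Mandorino [FM11] studied minimizing paths for potentials that are assumed to be Sobolev.

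*Brenier's conjecture.* For geodesics between measure-preserving maps of $[0,1]^3$, Brenier [Br13] conjectured that $p$ is semiconcave, or at least that its second space derivatives are measures. The conjecture is listed as open in [CP26].

### New results

**Theorem A.** *For all data, $p\in L^q(Q)$ for $1\le q<1+1/d$. In particular $Mp\in L^1(Q)$. An incompressible flow $\eta$ is optimal if and only if*

* **(a)** *$L(\omega)=c(\omega(0),\omega(1))$ for $\eta$-a.e. $\omega$, and*
* **(b)** *for a.e. $a$, the law of $(\omega(0),\omega(1))$ under $\eta_a$ is a $c$-optimal plan.*

*Moreover, $E/2=\int W_c(\gamma_{0,a},\gamma_{1,a})\,da$.*

**Theorem B.** *Let $\eta$ be optimal, $0<\tau<1/2$, and $I=[\tau,1-\tau]$.*

1. *We have $p\in L^2(I;W^{1,1}(\mathbb T^d))$ and $\int_I\|\nabla p(t)\|_{1}^2\,dt\le C_d/\tau$. For $\eta$-a.e. path, $\dot\omega$ is locally absolutely continuous on $(0,1)$ and*
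$$\ddot\omega(t)=-\nabla p(t,\omega(t))\quad\text{for a.e. }t.$$
2. *We have $p\in L^1(I;W^{1,b}(\mathbb T^d))$ for $1\le b<\frac d{d-1}$.*
3. *For $1\le q<\frac{d+1}{d-1}$ and $1\le r<\frac{d+1}d$,*
$$p\in L^q(I\times\mathbb T^d),\qquad \mathbb E_\eta\int_I|\dot\omega|^{2q}dt<\infty,\qquad \nabla p\in L^r(I\times\mathbb T^d).$$

**Theorem C.** *Let $D=\mathbb T^d$ or $[0,1]^d$, with $d\ge2$. There are measure-preserving maps $f,h$ of $D$ and a disc $B\subset(0,1)^2$ with the following property. The pressure between $f$ and $h$ is a bounded function of $(x_1,x_2)$ only, and on no nonempty open subset of $B$ does it agree a.e. with a continuous function. The same pressure occurs between the identity and a suitable measure-preserving plan.*

*In particular, $p$ is not semiconcave, $\nabla_x^2p$ is not a locally finite measure, and $p(t,\cdot)\notin W^{1,b}_{\rm loc}$ for any $b>2$.*

For $d=2$, the regularity $p\in L^1_{\rm loc}((0,1);W^{1,b})$ therefore always holds if $b<2$ and can fail if $b>2$. I do not settle the endpoint $b=2$, or the best exponent when $d\ge3$. The maps in Theorem C are not claimed to be invertible.

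In Sections 2–5 we fix an optimal $\eta$ and write $\mathbb E=\mathbb E_\eta$. By incompressibility, composition with $\omega(t)$ preserves all Lebesgue norms.

## 2. Newton's equation

Lemma 1 and the idea of shifting flows in space-time are due to Brenier [Br99]; see also [AF08]. The new point is to pass to the limit on path space, where the approximate accelerations are weakly compact in $L^1$.

**Lemma 1.** *For each $\varepsilon>0$ there are smooth functions $\phi^\varepsilon(t,x,a)$ and $P^\varepsilon(t,x)$, with $P^\varepsilon$ of zero spatial mean, such that*
$$\partial_t\phi^\varepsilon+\tfrac12|\nabla\phi^\varepsilon|^2+P^\varepsilon\le0,\qquad \int\phi^\varepsilon(1,\cdot)\,d\gamma_1-\int\phi^\varepsilon(0,\cdot)\,d\gamma_0\ge \frac E2-\varepsilon^2 .$$

*Proof.* Work in $C([0,1]\times\mathbb T^d\times\mathbb T^d;\mathbb R\times\mathbb R^d)$. Let $\mathcal K=\{(F,\Phi):F+\frac12|\Phi|^2\le0\}$. Let $\mathcal Y$ be the subspace of pairs $(\partial_t\phi+P,\nabla\phi)$ with $\phi,P$ smooth and $P$ of zero spatial mean. On $\mathcal Y$, the continuous functional $\Lambda(F,\Phi)=\mathbb E\int_0^1(F+\Phi\cdot\dot\omega)\,dt$ equals $\int\phi(1,\cdot)\,d\gamma_1-\int\phi(0,\cdot)\,d\gamma_0$.

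The point $(-1,0)$ lies in $\mathcal Y\cap\operatorname{int}\mathcal K$. By Fenchel–Rockafellar duality, $\sup_{\mathcal K\cap\mathcal Y}\Lambda$ is the minimum of the support function of $\mathcal K$ over the pairs of measures $(\mu,m)$ that agree with $\Lambda$ on $\mathcal Y$.

This support function is $\frac12\int|dm/d\mu|^2d\mu$ if $\mu\ge0$ and $m\ll\mu$, and $+\infty$ otherwise. The constraint expresses the continuity equation, the endpoint conditions and incompressibility. So the minimum is the value of Brenier's Eulerian–Lagrangian problem, which equals $E/2$ by [AF09, Theorem 4.1]. ∎

Define the defect
$$D^\varepsilon(t,x,a,v)=\tfrac12|v|^2-P^\varepsilon-\partial_t\phi^\varepsilon-v\cdot\nabla\phi^\varepsilon\ \ge\ \tfrac12|v-\nabla\phi^\varepsilon|^2.\tag{2.1}$$
By the chain rule, every flow $\nu$ satisfies
$$0\le\mathbb E_\nu\int_0^1D^\varepsilon(t,\omega,a,\dot\omega)\,dt\le\mathcal A(\nu)-\mathbb E_\nu\int_0^1P^\varepsilon(t,\omega)\,dt-\frac E2+\varepsilon^2.\tag{2.2}$$

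**Shifts.** Let $\zeta(t)=\min\{1,t/\tau,(1-t)/\tau\}$. For $\xi=(s,y)\in\mathbb R^{1+d}$ with $|\xi|\le\tau/2$, define the path $T_\xi\omega$ by
$$(T_\xi\omega)(t+s\zeta(t))=\omega(t)+\zeta(t)y .$$
This operation preserves endpoints and incompressibility, and
$$\mathcal A(T_\xi\nu)=\mathbb E_\nu\int_0^1\frac{|\dot\omega+\dot\zeta y|^2}{2(1+s\dot\zeta)}\,dt .$$
Consequently
$$\mathcal A(T_\xi\eta)+\mathcal A(T_{-\xi}\eta)-E=\mathbb E\int_0^1\frac{\dot\zeta^2\,|y-s\dot\omega|^2}{1-s^2\dot\zeta^2}\,dt\le\frac{C|\xi|^2}\tau .$$
Since $\mathcal A(T_{-\xi}\eta)\ge E/2$, applying (2.2) to $T_\xi\eta$ gives
$$\mathbb E\int_ID^\varepsilon\big(t+s,\omega(t)+y,a,\dot\omega(t)\big)\,dt\le\frac{C\varepsilon^2}\tau\qquad\text{for }|\xi|\le\varepsilon\le\tau/2.\tag{2.3}$$

**Mollification.** Let $k_\varepsilon$ be a standard even mollifier in $(t,x)$, supported in the ball of radius $\varepsilon$. Put $\psi^\varepsilon=k_\varepsilon*\phi^\varepsilon$ and $p^\varepsilon=k_\varepsilon*P^\varepsilon$. Let
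$$V^\varepsilon=\nabla\psi^\varepsilon,\qquad w^\varepsilon=\partial_t\nabla\psi^\varepsilon,\qquad S^\varepsilon=\nabla^2\psi^\varepsilon,$$
all evaluated at $(t,\omega(t),a)$. Along each path, $\frac d{dt}V^\varepsilon=w^\varepsilon+S^\varepsilon\dot\omega$.

In (2.4)–(2.6), norms are taken with respect to $dt|_I\otimes\eta$. The first derivatives of $k_\varepsilon$ have integral zero and $L^1$ norm at most $C/\varepsilon$. We may therefore subtract $\dot\omega(t)$ from $\nabla\phi^\varepsilon$ inside the convolutions defining $w^\varepsilon$ and $S^\varepsilon$. Then (2.1), (2.3) and Minkowski's inequality give
$$\|V^\varepsilon-\dot\omega\|_2\le C\varepsilon\tau^{-1/2},\qquad\|w^\varepsilon\|_2+\|S^\varepsilon\|_2\le C\tau^{-1/2}.\tag{2.4}$$

Next, with $a$ and $v$ fixed,
$$k_\varepsilon*D^\varepsilon=\tfrac12|v|^2-p^\varepsilon-(\partial_t+v\cdot\nabla)\psi^\varepsilon .$$
Apply $\nabla_x$ or $\partial_t\nabla_x$, and then set $x=\omega(t)$ and $v=\dot\omega(t)$. On the left, put the derivatives on the kernel and use $D^\varepsilon\ge0$ and (2.3). This gives
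$$\big\|w^\varepsilon+S^\varepsilon\dot\omega+\nabla p^\varepsilon(t,\omega)\big\|_1\le C\varepsilon/\tau,\tag{2.5}$$
$$\big\|\tfrac d{dt}w^\varepsilon+\partial_t\nabla p^\varepsilon(t,\omega)\big\|_1\le C/\tau.\tag{2.6}$$

**Proof of Theorem B(1).** By (2.4) and a diagonal argument, there is a sequence $\varepsilon\to0$ along which $w^\varepsilon\rightharpoonup w$ and $S^\varepsilon\rightharpoonup S$ in $L^2(dt|_I\otimes\eta)$ for every $\tau$. Since $\dot\omega$ is a fixed $L^2$ function, $S^\varepsilon\dot\omega\rightharpoonup S\dot\omega$ weakly in $L^1$.

Test the identity $\frac d{dt}V^\varepsilon=w^\varepsilon+S^\varepsilon\dot\omega$ against a countable dense family of test functions of $t$, and pass to the limit. For a.e. path, we find that $\dot\omega\in W^{1,1}_{\rm loc}(0,1)$ and $\ddot\omega=w+S\dot\omega$. By (2.5), $\nabla p^\varepsilon(t,\omega)\rightharpoonup-\ddot\omega$ weakly in $L^1$.

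Let $X$ be the space of functions in $L^1(I;W^{1,1})$ with zero spatial mean, normed by $\|\nabla f\|_{L^1}$. It is a Banach space by Poincaré's inequality. The map $f\mapsto\nabla f(t,\omega(t))$ embeds $X$ isometrically in $L^1(dt|_I\otimes\eta)$, so its range is weakly closed. Hence
$$p^\varepsilon\rightharpoonup\tilde p\ \text{ in }X,\qquad\ddot\omega=-\nabla\tilde p(t,\omega)\tag{2.7}$$
for some $\tilde p\in X$. Integration by parts shows that $\tilde p$ satisfies (1.1), so $\tilde p=p$.

Finally, put $g(t)=\||w(t)|+|S(t)|\|_{L^2(\eta)}$. By (2.4) and Hölder's inequality,
$$\int_Ig^2\,dt\le\frac C\tau,\qquad\|\nabla p(t)\|_b\le g(t)\big(1+\|\dot\omega(t)\|_{L^\beta(\eta)}\big)\quad\text{if }\frac1b=\frac12+\frac1\beta\le1.\tag{2.8}$$
Taking $\beta=2$ completes the proof. ∎

## 3. Integrability up to the initial and final times

The bound of Theorem B(1) allows $\|\nabla p(t)\|_1\sim1/t$, which is not integrable. We interpolate it with a weaker bound that is uniform in time.

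Let $\Pi_j$, $j\ge0$, be smooth Littlewood–Paley projections to spatial frequencies of size $2^j$. They satisfy $f=\sum_j\Pi_jf$ when $f$ has mean zero.

Take $\varphi=\nabla f$ in (1.1), with $f\in C_c^\infty(Q)$. By incompressibility,
$$\mathbb E\int\dot\omega\cdot\nabla\partial_tf\,dt=\mathbb E\int\Big(\frac d{dt}\big[\partial_tf(t,\omega)\big]-\partial_t^2f(t,\omega)\Big)dt=0 .$$
Hence $-\Delta p(t)=\sum_{i,k}\partial_i\partial_kR_{ik}(t)$ for a.e. $t$, where $R(t,x)=\mathbb E[\dot\omega\otimes\dot\omega\mid\omega(t)=x]$ and $\|R_{ik}(t)\|_1\le E$. The kernels of $\Pi_j\Delta^{-1}\partial_i\partial_k$ are bounded in $L^1$ uniformly in $j$. Therefore
$$\sup_j\|\Pi_jp(t)\|_1\le C\quad\text{for a.e. }t\in(0,1).\tag{3.1}$$

**Lemma 2.** *Let $f$ have mean zero and $\sup_j\|\Pi_jf\|_1\le A$. If $1\le b,m<\infty$, $0<\theta\le1$ and $\frac1m>1-\theta+\theta(\frac1b-\frac1d)$, then $\|f\|_m\le CA^{1-\theta}\|\nabla f\|_b^\theta$.*

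*Proof.* Let $\frac1n=1-\theta+\frac\theta b$. Since $\|\Pi_jf\|_b\le C2^{-j}\|\nabla f\|_b$, Hölder's inequality gives
$$\|\Pi_jf\|_n\le C2^{-j\theta}A^{1-\theta}\|\nabla f\|_b^\theta .$$
By Bernstein's inequality, passing from $L^n$ to $L^m$ costs at most $C2^{jd(1/n-1/m)_+}$. By hypothesis $d(\frac1n-\frac1m)<\theta$, so we can sum over $j$. ∎

Let $1<q<1+1/d$, and choose $\theta$ with $d(1-1/q)<\theta<1/q$. Lemma 2 with $b=1$, together with (3.1) and (2.8), gives $\|p(t)\|_q^q\le Cg(t)^{\theta q}$. For $\tau\le1/4$,
$$\int_\tau^{2\tau}g^{\theta q}\,dt\le\tau^{1-\theta q/2}(C/\tau)^{\theta q/2}\le C\tau^{1-\theta q}.$$
This is summable over dyadic $\tau$, and the same bound holds near $t=1$. Hence $p\in L^q(Q)$.

We fix such a $q$ for the next section. Both $Mp$ and $M^2p:=M(Mp)$ belong to $L^q(Q)$.

## 4. The optimality conditions on $[0,1]$

We follow the scheme of [AF09], namely Gaussian smoothing followed by measurable selection. To reach the endpoints, we let the smoothing radius depend on the path.

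The inequality $|z-e|^2\ge\frac12|z|^2-|e|^2$, applied in the Gaussian kernel, gives
$$|f|_\sigma(x')\le2^{d/2}\exp\Big(\frac{\operatorname{dist}(x,x')^2}{2\sigma^2}\Big)Mf(x).\tag{4.1}$$
For an $H^1$ path $\omega$ and $\delta>0$, put
$$\chi_\omega(t)=\min\Big\{\int_0^t(1+|\dot\omega|),\ \int_t^1(1+|\dot\omega|)\Big\},\qquad\omega^\delta=\omega+\delta\chi_\omega Y .$$
The path $\omega^\delta$ has the same endpoints as $\omega$. One of these endpoints is within distance $\chi_\omega(t)$ of $\omega(t)$. So (4.1) gives, for $0<t<1$,
$$\mathbb E_Y|f(\omega^\delta(t))|\le C_\delta\big(Mf(\omega(0))+Mf(\omega(1))\big).\tag{4.2}$$

**Proposition 3.** *Every flow $\nu$ with $\mathbb E_\nu N<\infty$ satisfies $\mathbb E_\nu L\ge E/2$.*

*Proof.* We first prove
$$\mathcal A(\nu)-\int_Qp\rho\ \ge\ E/2\tag{4.3}$$
for every flow such that $\omega(t)$ has a density $\rho(t,\cdot)$ with $\rho\in L^{q'}(Q)$.

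*Step 1.* Suppose that $\rho$ is bounded and equals $1$ for $t\notin I$. Apply (2.2) to $T_\xi\nu$ and average against $k_\varepsilon(\xi)\,d\xi$. Since $P^\varepsilon$ has zero spatial mean,
$$\int\mathcal A(T_\xi\nu)\,k_\varepsilon(\xi)\,d\xi-\int_{I\times\mathbb T^d}p^\varepsilon\rho\ \ge\ E/2-\varepsilon^2 .$$
Letting $\varepsilon\to0$ and using (2.7) gives (4.3).

*Step 2.* Suppose that $\rho\in L^{q'}(Q)$. Reparametrize the paths affinely onto $I$, keep them at rest outside $I$, and add $\sigma\zeta(t)Y$. Step 1 applies to the resulting flow. Let $\sigma\to0$ and then $\tau\to0$. The actions converge to $\mathcal A(\nu)$ and the densities converge to $\rho$ in $L^{q'}(Q)$. This proves (4.3).

*Step 3.* Let $\mathbb E_\nu N<\infty$. The endpoints $\omega(0)$ and $\omega(1)$ are uniformly distributed, so (4.2) gives
$$\mathbb E_\nu\mathbb E_Y|f(\omega^\delta(t))|\le C_\delta\|f\|_q .$$
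Thus the law of $(\omega^\delta,a)$ is a flow with density in $L^{q'}(Q)$. For this flow, (4.3) reads
$$\mathbb E_\nu\int_0^1\Big(\tfrac12|\dot\omega|^2+\tfrac{d\delta^2}2(1+|\dot\omega|)^2-p_{\delta\chi_\omega(t)}(t,\omega(t))\Big)dt\ \ge\ E/2 .$$
Let $\delta\to0$. Fatou's lemma applies because $|p_\sigma|\le Mp$, and it gives the claim. ∎

**Proof of Theorem A.** Integrability was proved in Section 3.

Choose shortest constant-speed geodesics $\ell_{x,y}$ in a Borel way, and let $\ell^1_{x,y}$ be their smoothings with $\delta=1$. By (4.2) with $f=Mp(t,\cdot)$,
$$c(x,y)\le\mathbb E_YN(\ell^1_{x,y})\le K(x)+K(y),\qquad K:=C\Big(1+\int_0^1M^2p(t,\cdot)\,dt\Big)\in L^1(\mathbb T^d).\tag{4.4}$$

We use the following standard facts [BS78, §7.7]. An infimum of a Borel function over fibres, such as $c$, has analytic strict sublevel sets and admits universally measurable approximate minimizers. The function $\lambda\mapsto\int c\,d\lambda$ also has analytic strict sublevel sets. Analytic subsets of a product admit universally measurable selections.

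Let $\lambda_a$ be any measurable family of couplings of $\gamma_{0,a}$ and $\gamma_{1,a}$, and let $\lambda=\int\lambda_a\,da$. We claim that
$$\int c\,d\lambda\ge E/2.\tag{4.5}$$
For $\delta>0$, select paths $\omega_{x,y}$ from $x$ to $y$ such that
$$L(\omega_{x,y})\le c_\delta(x,y):=\max\{c(x,y),-1/\delta\}+\delta .$$
By (4.4), the sets $G_n=\{(x,y):N(\omega_{x,y})\le n\}$ increase to a set of full $\lambda$-measure.

Sample $(x,y,a)$ from $\lambda_a\otimes da$. Follow $\omega_{x,y}$ if $(x,y)\in G_n$, and follow $\ell^1_{x,y}$ otherwise. Proposition 3 applies to this flow and gives
$$E/2\le\int_{G_n}c_\delta\,d\lambda+\int_{G_n^c}\big(K(x)+K(y)\big)d\lambda .$$
Letting $n\to\infty$ and then $\delta\to0$ proves (4.5).

Every incompressible flow $\nu$ has $\mathbb E_\nu N<\infty$ and $\mathbb E_\nu L=\mathcal A(\nu)$. For the optimal flow $\eta$, (4.5) therefore gives
$$E/2\le\mathbb E\,c(\omega(0),\omega(1))\le\mathbb EL=E/2 .$$
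This proves (a).

For (b), restrict to a Borel set of labels of full measure on which $K\in L^1(\gamma_{0,a}+\gamma_{1,a})$ and $\mathbb E_{\eta_a}N<\infty$. Consider the pairs $(a,\lambda')$ such that $\lambda'$ couples $\gamma_{0,a}$ and $\gamma_{1,a}$, and $\int c\,d\lambda'<\mathbb E_{\eta_a}L$. They form an analytic set. Suppose its projection to the labels had positive measure. Selecting $\lambda'$ there, and keeping the endpoint law of $\eta_a$ elsewhere, would contradict (4.5). This proves (b) and the formula for $E/2$.

Conversely, if an incompressible flow $\nu$ satisfies (a) and (b), then
$$\mathcal A(\nu)=\mathbb E_\nu L=\int W_c(\gamma_{0,a},\gamma_{1,a})\,da=E/2 .\qquad∎$$

## 5. Higher integrability

Estimate (2.8) bounds $\nabla p$ in terms of the velocity. We now use the minimality of paths to bound the velocity in terms of $p$, and then iterate. Constants may depend on $I$ and on the exponents. Put
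$$F(t)=(Mp+M^2p)(t,\omega(t)).$$

**Lemma 4.** *For $\eta$-a.e. $\omega$ and every interval $J\subset[0,1]$,*
$$\int_J|\dot\omega-v_J|^2\le C\int_JF,\qquad\int_J|\dot\omega|^2\le\frac C{|J|}+C\int_JF,$$
*where $v_J$ is the mean of $\dot\omega$ on $J$.*

*Proof.* Fix $\omega$ satisfying (a), with $N(\omega)<\infty$ and $F\in L^1(0,1)$. Let $\ell$ be an $H^1$ path on $J$ that agrees with $\omega$ on $\partial J$. Put $\chi=\operatorname{dist}(\omega,\ell)/(2\sqrt d)$, so that $d\,\dot\chi^2\le\frac14|\dot\omega-\dot\ell|^2$. Then
$$\mathbb E_Y\,Mp(t,\ell(t)+\chi(t)Y)\le CF(t).$$
This follows from (4.1) where $\chi(t)>0$, and is trivial where $\chi(t)=0$.

Replace $\omega$ on $J$ by $\ell+\chi Y$. The new path has finite $N$ almost surely. Using (a) and averaging in $Y$, we get
$$\int_J|\dot\omega|^2\le\int_J\Big(|\dot\ell|^2+\tfrac14|\dot\omega-\dot\ell|^2+CF\Big).$$
For the first estimate, take $\dot\ell=v_J$ and use $\int_J(|\dot\omega|^2-|v_J|^2)=\int_J|\dot\omega-v_J|^2$. For the second, take a shortest geodesic, for which $|\dot\ell|\le\sqrt d/|J|$, and use $\frac14|\dot\omega-\dot\ell|^2\le\frac12|\dot\omega|^2+\frac12|\dot\ell|^2$. ∎

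**Lemma 5.** *Let $p\in L^l(I;L^m)$ with $1\le l<\infty$ and $1<m<\infty$. Then $\dot\omega\in L^\alpha(I;L^\beta(\eta))$ for $1\le\alpha<2l$ and $1\le\beta<2m$.*

*Proof.* By the maximal inequality, $F\in L^l(I;L^m(\eta))$. Let $A_k$ denote averaging in time over the $2^k$ dyadic subintervals of $I$. It is a contraction on $L^l(I;L^m(\eta))$.

Put $z_k=A_{k+1}\dot\omega-A_k\dot\omega$. By Lemma 4,
$$|A_0\dot\omega|^2\le C(1+A_0F),\qquad|z_k|^2\le CA_kF .$$
So $A_0\dot\omega$ and the $z_k$ are uniformly bounded in $L^{2l}(I;L^{2m}(\eta))$.

On the other hand, $|z_k|\le2^{-k}A_k|\ddot\omega|$. By Theorem B(1), $\|z_k\|_{L^1(I;L^1(\eta))}\le C2^{-k}$. Interpolating by Hölder's inequality, with a small weight on this last bound, shows that $\|z_k\|_{L^\alpha(I;L^\beta(\eta))}$ decays geometrically. Since $\dot\omega=A_0\dot\omega+\sum_kz_k$, the lemma follows. ∎

**Proof of Theorem B(2).** Call $y\in(0,\frac12]$ *good* if $\dot\omega\in L^\alpha(I;L^{1/y}(\eta))$ for some $\alpha>2$. By conservation of energy, $\frac12$ is good.

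Let $y$ be good. By (2.8), $\nabla p\in L^l(I;L^b)$ for some $l>1$, where $\frac1b=\frac12+y$. As $b<2\le d$, Sobolev's inequality gives $p\in L^l(I;L^m)$ with $\frac1m=\frac12+y-\frac1d\in(0,1)$. By Lemma 5, every $y'\le\frac12$ with
$$y'>\frac y2+\frac14-\frac1{2d}$$
is good. The right side is a contraction in $y$ with fixed point $\frac12-\frac1d$. Hence every $y\in(\frac12-\frac1d,\frac12]$ is good. It follows that
$$\nabla p\in L^1(I;L^b),\qquad|w||\dot\omega|\in L^1(I;L^b(\eta)),\qquad p\in L^1(I;L^m)\tag{5.1}$$
whenever $1\ge\frac1b>1-\frac1d$ and $1\ge\frac1m>1-\frac2d$. ∎

**Proof of Theorem B(3).** We now use the second-order estimate (2.6). Let $\bar w(t,x)=\mathbb E[w(t)\mid\omega(t)=x]$, which lies in $L^2(I\times\mathbb T^d)$. Put
$$H=\Delta^{-1}\operatorname{div}\bar w\in L^2(I;H^1),\qquad Z=p+H,$$
where $\Delta^{-1}$ annihilates constants.

Test (2.6) against $\varphi(t,\omega(t))$, where $\varphi$ is a smooth vector field compactly supported in the interior of $I$ in time. Integrating by parts and letting $\varepsilon\to0$ gives
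$$\Big|\iint(\nabla p+\bar w)\cdot\partial_t\varphi\Big|\le C\|\varphi\|_\infty+\mathbb E\int_I|w||\dot\omega||\nabla\varphi(t,\omega)|\,dt .$$

Let $1<b<\frac d{d-1}$, so that $d<b'<\infty$. Take $\varphi=\chi(t)\nabla\Delta^{-1}f(x)$, with $\chi$ a test function and $f$ smooth. The Calderón–Zygmund and Morrey inequalities give
$$\|\nabla\Delta^{-1}f\|_\infty+\|\nabla^2\Delta^{-1}f\|_{b'}\le C\|f\|_{b'} .$$
Together with (5.1), this yields
$$\Big|\int_I\dot\chi(t)\int Z(t,x)f(x)\,dx\,dt\Big|\le C\|\chi\|_\infty\|f\|_{b'} .$$
Thus $t\mapsto\int Z(t)f$ has essential variation at most $C\|f\|_{b'}$. Its $L^1(I)$ norm obeys the same bound, and hence so does its $L^\infty(I)$ norm. Using a countable dense set of functions $f$, we obtain
$$Z\in L^\infty(I;L^b)\qquad\text{for }1\le b<\tfrac d{d-1}.$$

Also $Z\in L^1(I;L^m)$ for every $m$ as in (5.1). Let $1<q<\frac{d+1}{d-1}$. By Hölder's inequality, $Z\in L^q(I;L^n)$ whenever
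$$1\ge\frac1n>\frac1q\Big(1-\frac2d\Big)+\Big(1-\frac1q\Big)\Big(1-\frac1d\Big)=1-\frac1d-\frac1{qd}.$$
Our condition on $q$ allows $n=q$. So $Z\in L^q(I\times\mathbb T^d)$.

If $q\le2$, then $H\in L^q(I\times\mathbb T^d)$ as well. The only remaining case is $d=2$ and $2<q<3$. There, $\|\Pi_jH(t)\|_1\le C$ by (3.1) and the bound on $Z$. Lemma 2 with $b=2$ and $\theta=2/q$ gives $\|H(t)\|_q^q\le C\|\nabla H(t)\|_2^2$, which is integrable on $I$.

Hence $p=Z-H\in L^q(I\times\mathbb T^d)$ for all $q<\frac{d+1}{d-1}$. This range is open, so Lemma 5 gives the assertion on $\dot\omega$. Then (2.8) gives $\nabla p\in L^r(I\times\mathbb T^d)$ with $\frac1r=\frac12+\frac1{2q}$. This covers every $r<\frac{d+1}d$. ∎

## 6. A discontinuous pressure

We prove Theorem C, working first on $\mathbb T^2$. As in Brenier's example in the disc [Br89, §6], we distribute the particles over an energy shell, uniformly in position and direction. Their minimality will come from an upper curvature bound for the Maupertuis–Jacobi metric. Such a bound is compatible with a discontinuous pressure.

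**Step 1: the potential.** Let $B_j$, $1\le j\le5$, be the disc with centre $(\frac12,\frac12)$ and radius $j/20$. Let $(x_k)_{k\ge1}$ be dense in $B:=B_1$. Let $G\le0$ be a periodic Green function, so that $\Delta G=\delta_0-1$. Define
$$\Psi=\sum_{k\ge1}2^{-k}G(\cdot-x_k),\qquad u=e^\Psi .$$
Then $\Psi\in L^1$, $\Psi\le0$ and $\Delta\Psi\ge-1$. Moreover $\Psi$ is smooth outside $\overline{B_1}$.

We have $0<u\le1$ a.e., while $u(x)\to0$ as $x\to x_k$ for each $k$. A continuous representative of $u$ on an open subset of $B$ would vanish on a dense subset, and hence identically. So no such representative exists.

Let $\Psi_n$ be mollifications of $\Psi$, with radii less than $1/100$ and tending to $0$. Put $u_n=e^{\Psi_n}$. Then
$$0<u_n\le1,\qquad\Delta u_n\ge u_n\Delta\Psi_n\ge-1,\qquad u_n\to u\ \text{ a.e.},$$
and the $u_n$ are uniformly bounded in $C^2$ outside $B_2$.

Fix $\kappa\in C_c^\infty(B_5;[0,1])$ with $\kappa=1$ on $B_4$. For a small $\lambda>0$, independent of $n$, set
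$$U_n=\lambda\kappa e^{u_n},\qquad U=\lambda\kappa e^u .$$

**Step 2: the metric $\mathfrak g_n=e^{2u_n}|dx|^2$ has injectivity radius at least $\frac12$.** Its curvature is $-e^{-2u_n}\Delta u_n\le1$. If the injectivity radius were less than $\frac12$, Klingenberg's lemma [dC92, Ch. 13] would give a simple closed geodesic of length less than $1$. Since $\mathfrak g_n\ge|dx|^2$, this geodesic would be contractible, and so would bound a disc $\Omega\subset\mathbb T^2$. The Gauss–Bonnet theorem would then give
$$2\pi=\int_\Omega-\Delta u_n\,dx\le|\Omega|\le1,$$
a contradiction.

**Step 3: smooth flows.** Let $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $e_\vartheta^\perp=\partial_\vartheta e_\vartheta$. On $\mathbb T^2\times S^1$, consider
$$\dot x=U_n(x)e_\vartheta,\qquad\dot\vartheta=\nabla U_n(x)\cdot e_\vartheta^\perp.\tag{6.1}$$
This vector field is smooth and divergence free. With uniformly distributed initial data, the law $\eta_n$ of the path $\omega=x(\cdot)$ is therefore incompressible. Its paths satisfy
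$$|\dot\omega|=U_n(\omega),\qquad\ddot\omega=\nabla(\tfrac12U_n^2)(\omega).$$

We claim that, for small $\lambda$, each such path minimizes
$$J_n(\omega)=\frac12\int_0^1\big(|\dot\omega|^2+U_n(\omega)^2\big)dt$$
among paths with the same endpoints. Let $\tilde\omega$ be a competitor with $J_n(\tilde\omega)\le J_n(\omega)$. Since $J_n(\omega)\le e^2\lambda^2$, both paths have length at most $\sqrt2e\lambda<1/20$.

*Case $\omega(0)\in B_3$.* Both paths stay in $B_4$, where $U_n=\lambda e^{u_n}$. By (6.1), the Euclidean curvature of $\omega$ is $\nabla u_n\cdot e_\vartheta^\perp$. This says that $\omega$ is a reparametrized $\mathfrak g_n$-geodesic. Its $\mathfrak g_n$-length is at most $e^2\lambda<\frac12$, so it minimizes length by Step 2. Hence
$$J_n(\tilde\omega)\ge\int_0^1U_n(\tilde\omega)|\dot{\tilde\omega}|\,dt=\lambda\operatorname{length}_{\mathfrak g_n}(\tilde\omega)\ge\lambda\operatorname{length}_{\mathfrak g_n}(\omega)=J_n(\omega).$$

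*Case $\omega(0)\notin B_3$.* Both paths stay in a disc of radius $1/20$ disjoint from $B_2$. There $|\nabla^2(U_n^2)|\le C\lambda^2$. Write $\tilde\omega=\omega+z$ with $z\in H^1_0((0,1);\mathbb R^2)$. Taylor's formula, the equation of motion and Poincaré's inequality give, for small $\lambda$,
$$J_n(\tilde\omega)-J_n(\omega)\ge\frac12\int_0^1\big(|\dot z|^2-C\lambda^2|z|^2\big)dt\ge0 .$$

This proves the claim. Let $c_n(x,y)$ be the infimum of $J_n$ over paths from $x$ to $y$, and let $\gamma^n$ be the endpoint law of $\eta_n$. Then
$$\int c_n\,d\gamma^n=\int_{\mathbb T^2}U_n^2,\qquad\mathcal A(\eta_n)=\frac12\int_{\mathbb T^2}U_n^2.\tag{6.2}$$

**Step 4: the limit.** The paths are uniformly Lipschitz. So a subsequence of $\eta_n$ converges narrowly to an incompressible path law $\eta$, with endpoint law $\gamma$. By lower semicontinuity, $\mathcal A(\eta)\le\frac12\int U^2$.

The functions $c_n$ are uniformly bounded and equi-Lipschitz. Indeed, let $\delta=\operatorname{dist}(x,x')\le\frac12$. Travel from $x'$ to $x$ at unit speed, and then follow a competitor for $c_n(x,y)$ in the remaining time. This gives $c_n(x',y)\le C\delta+c_n(x,y)/(1-\delta)$, and $c_n$ is symmetric. Consequently $\int c_n\,d\gamma-\int c_n\,d\gamma^n\to0$.

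Let $\nu$ be any path law with endpoint law $\gamma$ and bounded density $\rho(t,x)$. By the definition of $c_n$,
$$\mathcal A(\nu)+\frac12\iint U_n^2\rho\ge\int c_n\,d\gamma .$$
Letting $n\to\infty$ and using (6.2), we obtain
$$\mathcal A(\nu)+\frac12\iint U^2\rho\ \ge\ \int U^2\ \ge\ \mathcal A(\eta)+\frac12\int U^2.\tag{6.3}$$

**Step 5: conclusion.** Almost every path of $\eta$ is constant or stays in $\overline{B_5}$. So $\eta$ is also a path law in $[0,1]^2$. Add $d-2$ independent uniform coordinates at rest, and keep the names $\eta,\gamma$ for the resulting laws on $D$. Inequality (6.3) remains valid on $D$, because projecting a competitor to $\mathbb T^2$ does not increase its action.

Taking $\rho=1$ shows that $\eta$ minimizes the action among incompressible path laws with endpoint law $\gamma$.

To identify the pressure, let $\varphi$ be a smooth vector field compactly supported in the interior of $(0,1)\times D$. Apply (6.3) to the law of $\omega+\varepsilon\varphi(t,\omega)$, whose density is $1-\varepsilon\operatorname{div}\varphi+O(\varepsilon^2)$ uniformly. Differentiating at $\varepsilon=0$ gives (1.1) with
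$$p=-\tfrac12U^2+\text{const}.$$
On $B$ this equals $-\frac{\lambda^2}2e^{2u}+\text{const}$. By Step 1, it has no continuous representative on any nonempty open subset of $B$.

It remains to attach labels. The choice $a=\omega(0)$ gives a flow from the identity to a plan. Alternatively, choose a Borel map $(f,h):D\to D\times D$ that pushes Lebesgue measure to $\gamma$. Such a map exists because Lebesgue measure has no atoms. The maps $f$ and $h$ preserve measure. Let $\eta_a$ be the conditional law of $\omega$ given the endpoints $(f(a),h(a))$. With either labelling, every competitor has endpoint law $\gamma$. So the labelled flow is optimal and has pressure $p$.

Finally, a function of two variables has a continuous representative in each of three cases: if it is semiconcave, if it lies in $W^{1,b}_{\rm loc}$ with $b>2$, or if its Hessian is a locally finite measure [De84]. Hence $p$ has none of these properties. ∎
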